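\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{Return to Equilibrium and Instability of Two-Temperature States for Interacting Heat Reservoirs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a Bose or Fermi gas in an infinitely long tube, with a smooth repulsive pair potential of finite range and arbitrary strength. We show that at every temperature and chemical potential the gas returns to equilibrium: each state normal with respect to the equilibrium state converges to it as time tends to infinity. We also show that two such gases at different temperatures, joined end to end, have no normal stationary state with bounded moments of the local energy.

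The proof uses no small parameter and no integrability. It combines a light cone for the infinite system with the observation that a Galilei boost which is too weak to be detected inside this cone still displaces the gas by a finite distance.
\end{abstract}

\section{Introduction}

A heat reservoir should forget a local disturbance, and two reservoirs at different temperatures should not come to rest once they touch. Both statements are theorems when the reservoirs are {\it ideal} gases coupled to a small system. The first, return to equilibrium, was proven in \cite{JP1,BFS,DJ} for weak coupling and in \cite{KMS} for weak tunnelling. The second was proven in \cite{JP2,DJ} and, under less restrictive conditions on the temperatures, by Merkli, M\"uck and Sigal \cite{MMS}. See \cite{DJP} for a recent survey. In all these works the reservoir dynamics is explicitly solvable, and irreversibility comes from the free escape of excitations to infinity. The same is true of the results on local perturbations of the XY chain and of the free Fermi gas \cite{Ro,BM}.

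Real reservoirs interact. In the general theory their ergodic properties are postulated, see e.g.\ \cite{Ru2}. We know of no proof of return to equilibrium, even in the time average, for a quantum gas with a general pair potential. In classical mechanics the known examples, such as hard rods \cite{AGL}, are again solvable.

In this paper we treat bosons or fermions in a tube $\R\times\Sigma$, where the cross-section $\Sigma$ is a torus of any size and dimension. They interact through a smooth repulsive potential of finite range. For all strengths of the potential, all positive temperatures and all chemical potentials we prove that
\begin{itemize}
\item[--] the equilibrium state and the dynamics exist in infinite volume;
\item[--] the gas returns to equilibrium, with a true limit $t\to\pm\infty$; in particular, zero is the only eigenvalue of its Liouville operator, and it is simple;
\item[--] if the two halves of the tube have different temperatures, then no normal state with bounded moments of the local energy is stationary.
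\end{itemize}

Spectral deformation and positive commutator methods start from a solvable generator, and none is available here. Our approach rests on Galilei covariance. Add the velocity $a/t$ to all particles. At time $t$ the gas is then displaced by the distance $a$. An observable at time $t$ depends, up to a small error, only on the initial data within a distance $R=t^{3/2}$. The relative entropy cost of boosting the gas in that region is of order $(a/t)^2R=a^2t^{-1/2}$, which tends to zero. Hence at late times one cannot distinguish an observable from its translates. Averaging over the translates turns ergodicity in space into mixing in time.

Boosts have been used for related purposes before. Narnhofer and Thirring \cite{NT1,NT2} derived mixing properties from Galilei invariance for fermions with a momentum cutoff in the interaction. There the tracial state is itself boost invariant. For relativistic fields, J\"akel, Narnhofer and Wreszinski \cite{JNW} obtained mixing properties for suitable states close to a given thermal state. For lattice systems, Ampelogiannis and Doyon \cite{AD} proved ergodicity along almost every space-time ray. These results leave open what happens in a given equilibrium state of finite temperature, in its own rest frame. Our entropy estimates are of the Mermin--Wagner type, in the form introduced by Fr\"ohlich and Pfister \cite{FP}. The proof of uniqueness of the equilibrium state is a variant of the bounded surface energy argument \cite{Ar,BLP}. The light cone is obtained by truncating the local energies and applying the Lieb--Robinson bound \cite{LR}; a similar strategy is used for lattice bosons in \cite{DLL}. For dilute quantum gases, time-dependent correlation functions were constructed by Ruelle \cite{Ru1}.

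We describe the model in Section \ref{s2} and state the results in Section \ref{s3}. Section \ref{s4} deals with the equilibrium state, Section \ref{s5} with the light cone and Section \ref{s6} with boosts. The main theorems are proven in Section \ref{s7}. Appendix \ref{aA} contains the construction of the dynamics and Appendix \ref{aB} the a priori bounds.

\section{Model and Mathematical Framework}\label{s2}

Let $\Sigma=(\R/w\Z)^{d-1}$, with $d\geq1$ and $w>0$ (a point if $d=1$). We write $x^1$ for the first coordinate of $x\in\R\times\Sigma$. For a large integer $\ell$ let $X_\ell=(\R/\ell\Z)\times\Sigma$, and let $\cF_\ell$ be the symmetric or the antisymmetric Fock space over $L^2(X_\ell)$. The Hamiltonian is
\begin{equation}
H=\sum_i\tfrac12p_i^2+\sum_{i<j}V(x_i-x_j),\qquad p_i=-i\nabla_{x_i}.
\end{equation}
We denote by $N$ the number operator and by $P$ the total momentum along the tube. For $\beta>0$ and $\mu\in\R$ set
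\begin{equation}
\rho_\ell=\frac{e^{-\beta(H-\mu N)}}{Z_\ell},\qquad \omega_\ell(B)=\Tr(\rho_\ell B),\qquad \tau^\ell_t(B)=e^{itH}Be^{-itH}.
\end{equation}

For a bounded open interval $I$, let $\cF(I)$ be the Fock space over $L^2(I\times\Sigma)$ and $N_I$ its number operator. Let $\fA(I)$ be the von Neumann algebra of bounded operators on $\cF(I)$ which commute with $N_I$. Algebras of disjoint intervals commute, for either statistics. The algebra of observables $\fA$ is the norm closure of $\bigcup_I\fA(I)$. A positive functional on $\fA$ is {\it locally normal} if it is given on each $\fA(I)$ by a density matrix, which we take to commute with $N_I$. Translations and boosts act on $\fA$ by
\begin{equation}
\alpha_a(B)=e^{-iaP}Be^{iaP},\qquad \gamma_v(B)=\Gamma(e^{-ivx^1})\,B\,\Gamma(e^{ivx^1}).
\end{equation}
They commute with each other, because observables conserve the particle number.

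Let $\fA_0$ be the linear span of the operators $\Gamma(u)$, where $u$ is unitary and $u-1$ has finite rank and a smooth, compactly supported kernel. This is a $*$-algebra, invariant under $\alpha_a$ and $\gamma_v$. The unitary group of $L^2(I\times\Sigma)$ acts irreducibly and inequivalently on the $n$-particle spaces, so $\fA_0\cap\fA(I)$ is strongly dense in $\fA(I)$. For $B\in\fA_0$ the commutators
$$\delta(B):=i[H,B]\qquad\mbox{and}\qquad i[P,B]$$
are localized in a bounded interval $I$ and do not depend on $\ell$. Since $u^*p^2u-p^2$ is bounded and $V$ will be bounded and of finite range, we have
\begin{equation}\label{smooth}
\|\delta(B)(1+N_I)^{-2}\|+\|[P,B](1+N_I)^{-1}\|\le C,\qquad \|(\gamma_v(B)-B)(1+N_I)^{-1}\|\le C|v|.
\end{equation}

We measure local regularity by the closed quadratic forms
$$Q_{I,m}=N_I^m+\dG\big((\nabla^m)^*\,1_{I\times\Sigma}\,\nabla^m\big)$$
on $\cF(I)$, with no boundary condition. A locally normal positive functional $\psi$ is called {\it tempered} if there are constants $c_m$ such that
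\begin{equation}\label{temp}
\psi(Q_{I,m})\le c_m\qquad\mbox{for all }m\geq0\mbox{ and all intervals $I$ of length one}.
\end{equation}
Similar bounds then hold on longer intervals. The form $Q_{I,1}$ has compact resolvent. Therefore the functionals obeying (\ref{temp}) with given constants form a norm compact set on each $\fA(I)$. Within this set, convergence on $\fA_0$ implies convergence in norm on each $\fA(I)$, and also convergence on local operators bounded by a power of $N_I$.

A {\it tempered solution} is a family $(\psi_t)_{t\in\R}$ which obeys (\ref{temp}) uniformly in $t$, is continuous in $t$ on $\fA_0$, and satisfies the Liouville--von Neumann equation
\begin{equation}\label{liou}
\frac{d}{dt}\psi_t(B)=\psi_t(\delta(B)),\qquad B\in\fA_0.
\end{equation}
By the preceding remark the right side is continuous in $t$. We use the same terms on $X_\ell$. A state $\psi$ is {\it stationary} if it is tempered and $\psi(\delta(B))=0$ for all $B\in\fA_0$.

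As usual, a functional is {\it $\phi$-normal} if it is given by a density matrix in the GNS representation of the state $\phi$.

Finally we describe two reservoirs in contact. A real function $\theta(x^1)$ defines a rotation of pairs of wave functions,
$$(f_1,f_2)\mapsto(\cos\theta\,f_1+\sin\theta\,f_2,\ -\sin\theta\,f_1+\cos\theta\,f_2).$$
Let $\Theta$ be its second quantization, acting on $\cF(I)\otimes\cF(I)$. It exchanges the two copies of the gas where $\theta=\pi/2$. Fix a measurable $\theta$ with $\theta=0$ for $x^1\le-1$ and $\theta=\pi/2$ for $x^1\geq1$. Given locally normal states $\omega_1,\omega_2$ we define the {\it reference state}
\begin{equation}\label{ref}
\omega_0(B)=(\omega_1\otimes\omega_2)\big(\Theta^*(B\otimes1)\Theta\big).
\end{equation}
It equals $\omega_1$ to the left of $-1$ and $\omega_2$ to the right of $1$. For a step function $\theta$ it is the product of the restrictions of $\omega_1$ and $\omega_2$ to the two half-tubes. If $\theta$ is smooth and $\omega_1,\omega_2$ are tempered, then $\omega_0$ is tempered.

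\section{Assumptions and Results}\label{s3}

We make a single assumption.
\begin{itemize}
\item[(A)] {\it Repulsive interaction of finite range.} The function $V\in C^\infty(\R\times\Sigma)$ is even, $V\geq0$, $V(0)>0$, and $V(x)=0$ for $|x^1|\geq r_0$.
\end{itemize}
It implies $\sum_{i<j}V(x_i-x_j)\geq cN^2/\ell-CN$, so that $Z_\ell<\infty$ for all $\beta$ and $\mu$. For a local observable $B$ we write
$$B_{n}=\frac1n\int_n^{2n}\alpha_a(B)\,da,\qquad B_{-n}=\frac1n\int_{-2n}^{-n}\alpha_a(B)\,da .$$
Our first result constructs the infinite system.

\begin{theorem}\label{t1}
Assume (A), and let $\beta>0$, $\mu\in\R$.

{\rm (i)} As $\ell\to\infty$, $\omega_\ell$ converges in norm on each $\fA(I)$ to a tempered, translation invariant state $\omega=\omega_{\beta,\mu}$. For every local $B=B^*$,
\begin{equation}\label{erg}
\lim_{n\to\infty}\omega\big((B_{\pm n}-\omega(B))^2\big)=0.
\end{equation}

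{\rm (ii)} Let $(\cH,\pi,\Omega)$ be the GNS representation of $\omega$ and $\fM=\pi(\fA)''$. There is a self-adjoint operator $L$ with $L\Omega=0$ such that $\tau_t=e^{itL}\cdot e^{-itL}$ leaves $\fM$ invariant, $\omega$ is a $(\tau,\beta)$-KMS state on $\fM$, and, omitting $\pi$,
\begin{equation}\label{corr}
\omega(A^*\tau_t(B)A)=\lim_{\ell\to\infty}\omega_\ell(A^*\tau_t^\ell(B)A),\qquad A,B\in\fA_0.
\end{equation}

{\rm (iii)} For a norm dense set of positive normal functionals $\psi$ on $\fM$, the family $\psi\circ\tau_t$ is a tempered solution.
\end{theorem}

Our main result is

\begin{theorem}\label{t2}
Assume (A), and let $\beta>0$, $\mu\in\R$. Then $e^{itL}\to|\Omega\rangle\langle\Omega|$ weakly as $t\to\pm\infty$. For every normal state $\psi$ on $\fM$ and every $B\in\fM$,
$$\lim_{t\to\pm\infty}\psi(\tau_t(B))=\omega(B).$$
\end{theorem}

For two reservoirs we have

\begin{theorem}\label{t3}
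Assume (A). Let $\omega_0$ be the reference state (\ref{ref}) with $\omega_j=\omega_{\beta_j,\mu_j}$, $j=1,2$. If $\beta_1\neq\beta_2$, then there is no $\omega_0$-normal stationary state.
\end{theorem}

{\it Remarks.\ } 1) By Theorem \ref{t2}, $\Omega$ is the only eigenvector of $L$, up to a factor. The centre of $\fM$ is pointwise invariant under $\tau$, so $\fM$ is a factor. By (\ref{corr}) and polarization, $\lim_{t}\lim_{\ell}\omega_\ell(A\tau^\ell_t(B))=\omega(A)\omega(B)$ for $A,B\in\fA_0$.

2) Theorem \ref{t3} has no condition on the size of the temperatures or of their difference. The proof applies whenever $\omega_1\ne\omega_2$. If $\omega_1=\omega_2=\omega$ and $\theta$ is smooth, then $\omega$ is an $\omega_0$-normal stationary state, see the end of Section \ref{s7}.

3) We do not construct the dynamics of general $\omega_0$-normal states. This is why stationarity is defined through (\ref{liou}) and includes the bounds (\ref{temp}). Nor do we treat a small system coupled to the gas at a fixed position, since this breaks Galilei covariance.

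4) We obtain no rate of convergence. It is essential that only one direction is infinite. With $D$ infinite directions the cost of the boost is of order $R^D/t^2$, which is not small for $D\geq2$ and $R\geq t$.

\section{The Equilibrium State}\label{s4}

In this section we prove Theorem \ref{t1}(i). By Proposition \ref{pB}, the states $\omega_\ell$ obey (\ref{temp}) with constants independent of $\ell$. So every sequence $\ell\to\infty$ has a subsequence along which $\omega_\ell$ converges in norm on each $\fA(I)$. The limits are tempered and translation invariant.

Let $S(\varrho|\rho)=\Tr\,\varrho(\log\varrho-\log\rho)$ be the relative entropy. If $\rho\propto e^{-\beta K}$ and $U$ is unitary, then
\begin{equation}\label{ent}
S(U\rho U^*|\rho)=\beta\,\Tr\,\rho\,(U^*KU-K).
\end{equation}
We also use Pinsker's inequality, $\|\varrho-\rho\|_1^2\le2S(\varrho|\rho)$, and the bound
\begin{equation}\label{var}
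\Tr(\varrho Y)\le S(\varrho|\rho)+\log\Tr(\rho\,e^{Y})
\end{equation}
for bounded self-adjoint $Y$, see \cite{OP}.

\begin{lemma}\label{swap}
Let $\theta$ be smooth, equal to $\pi/2$ on $[a,b]$ and to $0$ outside $[a-2,b+2]$. Let $\rho=\rho_\ell\otimes\rho_{\ell'}$, with the same $\beta,\mu$ in both factors and $\ell,\ell'\geq b-a+4r_0+8$. Then $S(\Theta\rho\Theta^*|\rho)\le C$, where $C$ depends on $\sup|\theta'|$ but not on $a,b,\ell,\ell'$.
\end{lemma}

{\it Proof.\ } We use (\ref{ent}), and regard the two copies as one gas with a two-valued internal label. The total particle number commutes with $\Theta$.

In the kinetic energy, conjugation by $\Theta$ adds $\theta'\sigma$ to the longitudinal momentum, where $\sigma$ is an off-diagonal Pauli matrix. The term linear in $\theta'$ moves a particle from one copy to the other, so its expectation in $\rho$ vanishes. The quadratic term is $\frac12\dG(\theta'^2)$.

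The potential energy is $\sum_{i<j}V(x_i-x_j)\Pi_{ij}$, where $\Pi_{ij}$ projects onto equal labels. This projection is unchanged by the rotation if $\theta$ vanishes at both points or equals $\pi/2$ at both. So only pairs within distance $r_0$ of $[a-2,a]\cup[b,b+2]$ contribute.

The total change is therefore bounded by the first two moments of the particle numbers in two intervals of fixed length. These are bounded by Proposition \ref{pB}. \qed

Let $\omega'$ and $\omega''$ be two limit points, possibly equal. Let $B=B^*$ be local and put $Y_n=(B_n-B_{-n})^2$. For large $n$ choose $\theta$ as in the lemma, equal to $\pi/2$ on the localization interval of $B_n$ and to $0$ on that of $B_{-n}$. Then
$$\Theta^*(Y_n\otimes1)\Theta=(1\otimes B_n-B_{-n}\otimes1)^2 .$$
Apply (\ref{var}) to $\lambda Y_n\otimes1$, with $\lambda>0$, and let $\ell,\ell'\to\infty$ along the two subsequences. This gives
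$$\omega'\big((B_{-n}-\omega'(B))^2\big)+\omega''\big((B_n-\omega''(B))^2\big)+\big(\omega'(B)-\omega''(B)\big)^2\le\frac{C+\log\omega'(e^{\lambda Y_n})}{\lambda}.$$
Translations are implemented by a strongly continuous unitary group in the GNS representation of $\omega'$. By the mean ergodic theorem $\omega'(Y_n)\to0$. Since $0\le Y_n\le4\|B\|^2$, also $\omega'(e^{\lambda Y_n})\to1$. Let $n\to\infty$ and then $\lambda\to\infty$. We obtain $\omega'=\omega''$ and (\ref{erg}). \qed

\section{Propagation of Local Perturbations}\label{s5}

Choose $0\le\chi\in C_0^\infty((-1,1))$ such that the functions $\chi_j(x)=\chi(x^1-j)$, $j\in\Z$, sum to one. Let $r=r_0+1$ and $I_j=(j-r,j+r)$. Let $t_j$ be the self-adjoint operator on $L^2(I_j\times\Sigma)$ defined by the closure of the form $\frac12\int\chi_j|\nabla f|^2$. The local energies
$$h_{j,1}=\dG(t_j),\qquad h_{j,2}=\tfrac12\sum_{i\neq i'}\chi_j(x_i)V(x_i-x_{i'})$$
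are nonnegative self-adjoint operators affiliated with $\fA(I_j)$. We write $\nu=(j,1)$ or $(j,2)$, and $|\nu|=|j|$. Formally $H=\sum_\nu h_\nu$.

We have $h_{j,2}\le CN_{I_j}^2$. For $m\geq1$ we also have
$$h_{j,1}^{2m}\le N_{I_j}^{2m-1}\dG(t_j^{2m})\le N_{I_j}^{4m}+\dG(t_j^{4m}),$$
and $t_j^{2m}$ is a differential operator of order $4m$ with smooth coefficients. Hence (\ref{temp}) implies
\begin{equation}\label{mom}
\sup_\nu\psi(h_\nu^m)<\infty\qquad\mbox{for all }m.
\end{equation}

For a large integer $R$ define
\begin{equation}
\hat h_\nu=h_\nu\,1(h_\nu\le R^{1/4}),\qquad K_R=\sum_{|\nu|\le R}\hat h_\nu,\qquad\tau^R_t(B)=e^{itK_R}Be^{-itK_R}.
\end{equation}
The operator $K_R$ is bounded and belongs to $\fA(J_R)$, where $J_R=(-2R,2R)$. It does not depend on $\beta$, $\mu$ or $\ell$.

\begin{lemma}\label{cone}
Let $(\psi_t)$ be a tempered solution, on the infinite tube or on $X_\ell$ with $\ell\geq10R$. For $B\in\fA(I)$, $R\geq R_0(I)$ and $|t|\le R^{2/3}$,
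$$|\psi_t(B)-\psi_0(\tau_t^R(B))|\le C\|B\|/R .$$
The constant $C$ depends on the solution only through the constants $c_m$ in (\ref{temp}).
\end{lemma}

{\it Proof.\ } Let $\Psi_s$ be the GNS vector of $\psi_s$. For a bounded local $Y$ put
$$\psi_s([h_\nu,Y])=\langle h_\nu\Psi_s,Y\Psi_s\rangle-\langle\Psi_s,Yh_\nu\Psi_s\rangle .$$
This vanishes unless $I_j$ meets the localization interval of $Y$.

By (\ref{temp}), the eigenvectors of the local density matrices of $\psi_s$ lie in all Sobolev spaces. On such vectors the $h_\nu$ act as differential operators, and elements of $\fA_0$ preserve this regularity. Therefore $\psi_s(\delta(Y))=\sum_\nu i\psi_s([h_\nu,Y])$ for $Y\in\fA_0$. By Kaplansky's density theorem and dominated convergence, the integrated form of (\ref{liou}) extends to all bounded local $Y$:
$$\psi_{s'}(Y)-\psi_s(Y)=\int_s^{s'}\sum_\nu i\psi_u([h_\nu,Y])\,du .$$
On each $\fA(I')$ the integrand is bounded by a constant times $\|Y\|$.

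The family $Y_s=\tau^R_{t-s}(B)$ is smooth in norm and is localized in $(-R-r,R+r)$. So we can apply the last identity to it, and obtain
\begin{equation}\label{duh}
\psi_t(B)-\psi_0(\tau^R_t(B))=i\int_0^t\Big\{\sum_{|\nu|\le R+2r}\psi_s([h_\nu-\hat h_\nu,Y_s])+\sum_{R<|\nu|\le R+2r}\psi_s([\hat h_\nu,Y_s])\Big\}ds .
\end{equation}
By (\ref{mom}) and Chebyshev's inequality, $\|(h_\nu-\hat h_\nu)\Psi_s\|\le CR^{-3}$. So the first sum contributes at most $C|t|R^{-2}\|B\|$.

The terms of $K_R$ have norm at most $R^{1/4}$, and each of them commutes with all but a bounded number of the others. For such a Hamiltonian the Lieb--Robinson bound \cite{LR} (see also \cite{BR}, Section 6.2.1) gives
$$\|[\hat h_\nu,\tau^R_s(B)]\|\le2R^{1/4}\|B\|\sum_{k\geq cR}\frac{(CR^{1/4}|s|)^k}{k!},\qquad|\nu|>R,$$
with $c>0$. Indeed, a chain of overlapping intervals $I_j$ from $I$ to the boundary has at least $cR$ members. Since $R^{1/4}|s|\le R^{11/12}$, the right side is $O(e^{-R})\|B\|$. This bounds the second sum in (\ref{duh}). \qed

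Parts (ii) and (iii) of Theorem \ref{t1} are deduced from this lemma in Appendix \ref{aA}.

\section{Local Galilei Transformations}\label{s6}

Let $\|\cdot\|_R$ denote the norm of a functional restricted to $\fA(J_R)$. In this section $\phi$ is either an equilibrium state $\omega$, or a reference state $\omega_0$ built from two equilibrium states. We first show that a slow boost is locally invisible.

\begin{lemma}\label{boost}
We have $\|\phi\circ\gamma_v-\phi\|_R\le C|v|R^{1/2}$. If $\psi$ is $\phi$-normal, then $\|\psi\circ\gamma_v-\psi\|_R\to0$ whenever $R\to\infty$ and $|v|R^{1/2}\to0$.
\end{lemma}

{\it Proof.\ } Choose a smooth real function $F(x^1)$, supported in $(-3R,3R)$, with $F=vx^1$ on $J_R$ and $|F'|\le C|v|$. The unitary $G=\Gamma(e^{iF})$ satisfies $G^*BG=\gamma_v(B)$ for $B\in\fA(J_R)$. It commutes with $N$ and with the potential energy, and
$$G^*HG-H=\tfrac12\dG\big(p^1F'+F'p^1+F'^2\big),$$
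where $p^1$ is the longitudinal momentum. Since $\omega_\ell$ is translation invariant, the expectation of the terms linear in $F'$ is proportional to $\int F'=0$. By (\ref{ent}),
$$S(G\rho_\ell G^*|\rho_\ell)=\frac{\beta\,\omega_\ell(N)}{2\ell}\int F'^2\,dx^1\le Cv^2R .$$
Pinsker's inequality and the limit $\ell\to\infty$ prove the first claim for $\phi=\omega$. The boost of both copies commutes with $\Theta$, so
$$\|\omega_0\circ\gamma_v-\omega_0\|_R\le\|\omega_1\circ\gamma_v-\omega_1\|_R+\|\omega_2\circ\gamma_v-\omega_2\|_R .$$
This proves the first claim for $\phi=\omega_0$.

Finite sums of functionals $\psi=\phi(A^*\cdot A)$ with local $A$ are norm dense among the positive $\phi$-normal functionals. It therefore suffices to prove the second claim for one such $\psi$. Put $\tilde A=\gamma_{-v}(A)$. For large $R$ and $Y\in\fA(J_R)$ with $\|Y\|\le1$,
$$\psi(\gamma_v(Y))=\phi\big(\gamma_v(\tilde A^*Y\tilde A)\big)=\phi(\tilde A^*Y\tilde A)+O(|v|R^{1/2}).$$
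As $v\to0$, $\tilde A\to A$ strongly in a fixed local algebra. Since $\phi$ is locally normal, $\phi(\tilde A^*Y\tilde A)-\psi(Y)\to0$ uniformly in $Y$. \qed

The next proposition is the central step of the paper.

\begin{proposition}\label{key}
Let $(\psi_t)$ be a tempered solution on the infinite tube, with $\psi_0$ $\phi$-normal. Then for all $B\in\fA_0$ and $a\in\R$,
$$\lim_{t\to\pm\infty}\psi_t\big(\alpha_a(B)-B\big)=0 .$$
\end{proposition}

{\it Proof.\ } For $|v|\le1$ define
$$\psi^v_s=\psi_s\circ\alpha_{-vs}\circ\gamma_v .$$
By the Leibniz rule these functionals obey (\ref{temp}), with constants independent of $s$ and $v$. The identity
$$\Gamma(e^{-ivx^1})\,H\,\Gamma(e^{ivx^1})=H+vP+\tfrac12v^2N$$
gives $\gamma_v(\delta(B))=\delta(\gamma_v(B))+iv[P,\gamma_v(B)]$. Moreover $\delta$ commutes with translations, and $\frac{d}{da}\alpha_a(B)=-i[P,\alpha_a(B)]$. By the chain rule,
$$\frac{d}{ds}\psi_s^v(B)=\psi_s\Big(\big(\delta+iv[P,\,\cdot\,]\big)\alpha_{-vs}\gamma_v(B)\Big)=\psi_s^v(\delta(B)).$$
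So $(\psi^v_s)$ is a tempered solution, with initial value $\psi_0\circ\gamma_v$.

Apply Lemma \ref{cone} to both solutions. Since $\tau_t^R(B)\in\fA(J_R)$, we get
\begin{equation}\label{main}
\big|\psi_t(\alpha_{-vt}\gamma_v(B))-\psi_t(B)\big|\le\|B\|\Big(\|\psi_0\circ\gamma_v-\psi_0\|_R+C/R\Big)
\end{equation}
for $|t|\le R^{2/3}$ and large $R$. Now choose
$$v=-a/t,\qquad R=\lceil|t|^{3/2}\rceil .$$
Then $|v|R^{1/2}=O(|t|^{-1/4})$, and the right side of (\ref{main}) tends to zero by Lemma \ref{boost}. On the left side, $\psi_t(\alpha_a\gamma_v(B))=\psi_t(\alpha_a(B))+O(|v|)$ by (\ref{smooth}) and (\ref{temp}). \qed

\section{Return to Equilibrium and Absence of Normal Stationary States}\label{s7}

{\it Proof of Theorem \ref{t2}.\ } Let $B\in\fA_0$ and $a\in\R$. By Theorem \ref{t1}(iii) and Proposition \ref{key},
$$\psi\big(\tau_t(\alpha_a(B)-B)\big)\to0$$
for a norm dense set of positive normal functionals $\psi$. The same then holds for all normal functionals. Taking $\psi=\langle\Phi,\cdot\,\Omega\rangle$ with $\Phi\in\cH$, we see that $e^{itL}(\alpha_a(B)-B)\Omega\to0$ weakly. By dominated convergence in $a$,
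$$e^{itL}(B_n-B)\Omega\to0\quad\mbox{weakly, for each }n .$$
By (\ref{erg}), $B_n\Omega\to\omega(B)\Omega$ in norm as $n\to\infty$. Hence $e^{itL}B\Omega\to\omega(B)\Omega$ weakly. Since $\fA_0\Omega$ is dense in $\cH$, this proves the first claim.

As $\omega$ is a KMS state, $\Omega$ is cyclic for $\fM'$. For $A'\in\fM'$ and $B\in\fM$,
$$\langle A'\Omega,\tau_t(B)A'\Omega\rangle=\langle A'^*A'\Omega,e^{itL}B\Omega\rangle\to\|A'\Omega\|^2\,\omega(B).$$
Every normal state is a norm limit of finite sums of such vector functionals. This proves the second claim. \qed

{\it Proof of Theorem \ref{t3}.\ } Suppose that $\psi$ is an $\omega_0$-normal stationary state. Proposition \ref{key}, applied to the constant solution, shows that $\psi(\alpha_a(B))=\psi(B)$ for all $B\in\fA_0$ and all $a$.

Let $\Omega_0$ be the GNS vector of $\omega_0$. By (\ref{erg}), $(B_n-\omega_2(B))\Omega_0\to0$. The operators $B_n$ are uniformly bounded and eventually commute with any given local observable. So $B_n\to\omega_2(B)$ strongly in the GNS representation of $\omega_0$. Hence $\psi(B)=\psi(B_n)\to\omega_2(B)$. In the same way $\psi(B)=\psi(B_{-n})\to\omega_1(B)$. Thus $\omega_1=\omega_2=:\omega$.

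It remains to exclude this when $\beta_1\neq\beta_2$. By Appendix \ref{aA}, $\tau_t$ is the strong limit of $\tau_t^R$, and $\tau^R_t$ does not involve $\beta$ or $\mu$. So the two Liouville operators coincide, and the modular operator of $\Omega$ equals both $e^{-\beta_1L}$ and $e^{-\beta_2L}$. Hence $L=0$. By Theorem \ref{t2}, $\cH={\mathbb C}\Omega$, so $\omega$ is multiplicative. The only multiplicative normal state on $\fA(I)$ is the vacuum. Therefore $\omega$ has density zero.

However, the density is positive. Restrict the particles to unit intervals separated by the distance $r_0$, with Dirichlet conditions and at most one particle in each. By the min-max principle this shows $\log Z_\ell(\mu)\geq c\ell$ with $c>0$. Comparison with the ideal gas gives $\log Z_\ell(\mu')\le c\ell/2$ for a sufficiently negative $\mu'<\mu$, uniformly in $\ell$. By convexity in $\mu$, $\beta(\mu-\mu')\omega_\ell(N)\geq c\ell/2$. This is a contradiction. \qed

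To justify the last statement of Remark 2, let $\omega_1=\omega_2=\omega$ and let $\theta$ be smooth. Apply Lemma \ref{swap} with $a=1$ and $b\to\infty$. By monotonicity and lower semicontinuity, the relative entropy of $\omega_0$ with respect to $\omega$ is bounded on $\fA(I)$, uniformly in $I$. So $\omega_0$ is $\omega$-normal \cite{Ar,OP}. Since $\fM$ is a factor, $\omega$ is in turn $\omega_0$-normal. Finally $\omega$ is stationary, as a limit of the stationary states $\omega_\ell$.

\appendix
\section{Existence of the Dynamics}\label{aA}

We prove Theorem \ref{t1}(ii) and (iii). Write $\|Y\|_\ell=\omega_\ell(Y^*Y)^{1/2}$. For $A\in\fA_0$, (\ref{smooth}) and Proposition \ref{pB} give $\|\tau^\ell_s(A)-A\|_\ell\le C|s|$. Let $\varphi_\epsilon$ be the centred Gaussian density of variance $\epsilon^2$, and put
$$A^\ell_\epsilon=\int\varphi_\epsilon(s)\,\tau_s^\ell(A)\,ds .$$
Then, uniformly in $\ell$,
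$$\|A_\epsilon^\ell-A\|_\ell\le C\epsilon,\qquad\|\rho_\ell^{-1/2}A^\ell_\epsilon\rho_\ell^{1/2}\|\le e^{\beta^2/8\epsilon^2}\|A\| .$$
The second bound follows by shifting the contour of integration by $i\beta/2$.

Let $Z$ be a linear combination of time translates of such operators. Then $Z\rho_\ell Z^*\le C_\epsilon\rho_\ell$. So $\omega_\ell(Z^*\tau^\ell_t(\cdot)Z)$ is dominated by $C_\epsilon\omega_\ell$ for all $t$. It is therefore a tempered solution on $X_\ell$, with constants independent of $\ell$ and of the time translations. Lemma \ref{cone} and polarization give, for two such operators,
\begin{equation}\label{a1}
\big|\omega_\ell\big(Z_1^*(\tau_t^\ell(B)-\tau_t^R(B))Z_2\big)\big|\le C_\epsilon/R,\qquad|t|\le R^{2/3},\ \ \ell\geq10R .
\end{equation}

Take $B=\Gamma(u)\in\fA_0$, $Z_1=\tau_t^\ell(B^\ell_\epsilon)$ and $Z_2=1$. Since $B$ is unitary,
$$\|\tau_t^\ell(B)-\tau_t^R(B)\|_\ell^2=2\,{\rm Re}\,\omega_\ell\big(\tau_t^\ell(B)^*(\tau_t^\ell(B)-\tau_t^R(B))\big)\le C\epsilon+C_\epsilon/R .$$
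By linearity, for every $B\in\fA_0$ there is a function $\eta(R)\to0$ such that
\begin{equation}\label{a2}
\|\tau_t^\ell(B)-\tau_t^R(B)\|_\ell\le\eta(R),\qquad|t|\le R^{2/3},\ \ \ell\geq10R .
\end{equation}

Compare two values of $R$ in (\ref{a2}) and let $\ell\to\infty$. It follows that $\tau_t^R(B)\Omega$ converges as $R\to\infty$, locally uniformly in $t$. Call the limit $U_tB\Omega$. By (\ref{a2}) and the invariance of $\omega_\ell$,
\begin{equation}\label{a3}
\langle U_sA\Omega,U_tB\Omega\rangle=\lim_{\ell\to\infty}\omega_\ell(A^*\tau^\ell_{t-s}(B))=\langle A\Omega,U_{t-s}B\Omega\rangle,\qquad A,B\in\fA_0 .
\end{equation}
Hence $U_t$ is a well defined isometry of $\cH$, and $U_s^*U_t=U_{t-s}$. So $U_t=e^{itL}$ is a strongly continuous unitary group, and $L\Omega=0$.

Since $\tau_t^R$ is multiplicative and isometric,
$$U_tBA\Omega=\lim_R\tau_t^R(B)\tau^R_t(A)\Omega=\lim_R\tau_t^R(B)\,U_tA\Omega .$$
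Thus $\tau_t^R(B)\to U_tBU_t^*=:\tau_t(B)$ strongly. In particular $\tau_t(B)\in\fM$, and $\tau_t$ is a group of automorphisms of $\fM$.

The KMS condition can be written as
$$\int f(t)\,\omega(A\tau_t(B))\,dt=\int f(t+i\beta)\,\omega(\tau_t(B)A)\,dt$$
for all $f$ with Fourier transform in $C_0^\infty$ (\cite{BR}, Proposition 5.3.12). It holds for $\omega_\ell$ and $\tau^\ell$. By (\ref{a3}) it passes to the limit for $A,B\in\fA_0$, and it extends to $\fM$ by density.

Finally, fix $A\in\fA_0$ and put
$$A_\epsilon=\int\varphi_\epsilon(s)\tau_s(A)\,ds,\qquad \psi=\omega(A_\epsilon^*\cdot A_\epsilon),\qquad\psi^\ell=\omega_\ell(A_\epsilon^{\ell\,*}\cdot A^\ell_\epsilon).$$
By (\ref{a2}), $\psi^\ell(Y)\to\psi(Y)$ for every local $Y$. Take $Y=\tau_t^R(B)$ and use (\ref{a1}). This shows that $\psi^\ell(\tau_t^\ell(B))\to\psi(\tau_t(B))$ for $B\in\fA_0$. Letting $\epsilon\to0$ gives (\ref{corr}).

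For fixed $\epsilon$, the families $\psi^\ell\circ\tau_t^\ell$ are tempered solutions with constants independent of $\ell$. By the compactness noted after (\ref{temp}), both (\ref{temp}) and the integrated form of (\ref{liou}) pass to the limit. So $\psi\circ\tau_t$ is a tempered solution. Since $A_\epsilon\Omega\to A\Omega$, finite sums of such functionals $\psi$ are norm dense among the positive normal functionals. \qed

\section{Bounds on Local Particle Numbers and Momenta}\label{aB}

\begin{proposition}\label{pB}
Assume (A). For all $\beta>0$ and $\mu\in\R$, the states $\omega_\ell$ satisfy (\ref{temp}) with constants independent of $\ell$.
\end{proposition}

{\it Proof.\ } Put $K=H-\mu N$. By elliptic regularity, each Sobolev norm of an eigenfunction of $K$ is bounded by a polynomial in its energy and particle number. So all traces below converge for fixed $\ell$.

We use a linearized form of the energy-entropy balance inequality (cf.\ \cite{BR}, Theorem 5.3.15). For $\lambda\in\R$,
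\begin{equation}\label{eeb}
\omega_\ell(A^*[A,K])\le\lambda\,\omega_\ell(A^*A)+\beta^{-1}e^{-\beta\lambda}\,\omega_\ell(AA^*).
\end{equation}
To see this, expand in eigenvectors of $K$ and apply $E\le\lambda+\beta^{-1}e^{\beta(E-\lambda)}$ to the differences $E$ of eigenvalues. Let $e_k$ be the normalized plane waves on $X_\ell$, and let $W_i=\sum_{j\neq i}V(x_i-x_j)$.

\medskip
{\it Step 1: particle numbers.} Choose a smooth $g\not\equiv0$ with $0\le g\le1$. Take its support so small that $V(x-y)\geq v_0>0$ for $x,y\in{\rm supp}\,g$. Put $n=\dG(g^2)$, and let $N_g\geq n$ be the number of particles in ${\rm supp}\,g$. For $m\geq1$ let
$$A_k=\varphi\,a(ge_k),\qquad\varphi=n^m .$$
Write $g_i=g(x_i)$, and let $\varphi_i=(n-g_i^2)^m$, which does not depend on $x_i$. We have $[A_k,K]=\varphi[a(ge_k),K]+[\varphi,K]a(ge_k)$, and
$${\rm Re}\,(g^2p^2)=gp^2g-|\nabla g|^2,\qquad{\rm Re}\,(\varphi[\varphi,K])=-\tfrac12|\nabla\varphi|^2\geq-Cn^{2m-1}.$$
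Here $\nabla\varphi$ is the gradient in all particle coordinates. Summing over $k$ we find
$${\rm Re}\sum_kA_k^*[A_k,K]\geq\sum_i\varphi_i^2\big(\tfrac12g_ip_i^2g_i+g_i^2W_i\big)-C(1+N_g)^{2m+1},$$
$$\sum_k\tfrac12k^2A_k^*A_k=\sum_i\tfrac12\varphi_i^2\,g_ip_i^2g_i .$$
For either statistics, $A_kA_k^*\le\|ge_k\|^2(1+N_g)^{2m+1}$, and $\|ge_k\|^2\le C/\ell$.

Apply (\ref{eeb}) to $A_k$ with $\lambda=k^2/2$, and sum over $k$. The kinetic terms cancel, and $\ell^{-1}\sum_ke^{-\beta k^2/2}\le C$. Since $W_i\geq v_0(n-g_i^2)$ for $x_i\in{\rm supp}\,g$, we obtain
$$v_0\,\omega_\ell\big(n\,(n-1)_+^{2m+1}\big)\le C\,\omega_\ell\big((1+N_g)^{2m+1}\big).$$
The operator $N_g$ is bounded by a constant times a finite sum of translates of $n$. These commute, and $\omega_\ell$ is invariant under all translations of $X_\ell$. Hence
$$\omega_\ell(n^{2m+2})\le C\big(1+\omega_\ell(n^{2m+1})\big).$$
By H\"older's inequality $\omega_\ell(n^{2m+2})\le C$. Covering $I\times\Sigma$ by translates again, we see that all moments of $N_I$ are bounded uniformly in $\ell$.

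\medskip
{\it Step 2: momenta.} Let $m\geq0$. Apply (\ref{eeb}) to $A=a(e_k)$ with $\lambda=k^2/4$, multiply by $|k|^{2m}$ and sum over $k$. Since $AA^*\le1+A^*A$ and $\omega_\ell(N)\le C\ell$, this gives
\begin{equation}\label{b2}
{\rm Re}\,\omega_\ell\Big(\sum_i|p_i|^{2m}\big(\tfrac14p_i^2+W_i-\mu\big)\Big)\le C\ell .
\end{equation}

Fix $i$ and the positions of the other particles, and regard a wave function $\Psi$ as a function of $x_i$. Let $\Delta_j=[j,j+1]\times\Sigma$. Let $\kappa_j-1$ be the number of other particles within longitudinal distance $r_0$ of $\Delta_j$. On $\Delta_j$, the function $W_i-\mu$ and its derivatives up to order $m$ are bounded by $C\kappa_j$. We use the interpolation inequality
$$\sum_{l\le m}\|\nabla^l\Psi\|^2_{\Delta_j}\le\epsilon\|\nabla^{m+1}\Psi\|^2_{\Delta_j}+C\epsilon^{-m}\|\Psi\|^2_{\Delta_j},\qquad0<\epsilon\le1,$$
with $\epsilon$ equal to a small constant times $1/\kappa_j$. It yields
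$$\big|\langle\nabla^m\Psi,\nabla^m(W_i-\mu)\Psi\rangle\big|\le\tfrac18\|\nabla^{m+1}\Psi\|^2+C\sum_j\kappa_j^{m+1}\|\Psi\|^2_{\Delta_j}.$$
Sum over $i$ and take the expectation in $\omega_\ell$. By Step 1 the last term contributes at most $C\ell$. So (\ref{b2}) implies $\omega_\ell(\dG(|p|^{2m+2}))\le C\ell$. By translation invariance,
$$\omega_\ell\Big(\dG\big((\nabla^{m+1})^*1_{I\times\Sigma}\nabla^{m+1}\big)\Big)=\frac{|I|}{\ell}\,\omega_\ell\big(\dG(|p|^{2m+2})\big)\le C|I| .$$
Together with Step 1 this proves (\ref{temp}). \qed

\end{document}
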